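# Asymptotic stability of the catenoid in $\mathbb R^{1+3}$ without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear asymptotic stability of the classical catenoid under the vanishing mean curvature flow in $\mathbb R^{1+3}$, with no symmetry assumption, for data on a Lipschitz manifold of codimension five. One condition removes the unstable mode, and four remove the resonances of horizontal translation. All five are necessary in our class of decaying solutions. Under any symmetry fixing no nonzero horizontal vector, the codimension is one. This extends the theorem of Donninger, Krieger, Szeftel and Wong, which assumes both rotational and reflection symmetry.

## 1. Introduction

### 1.1 Previous results

After earlier work of Krieger and Lindblad [2], Donninger, Krieger, Szeftel and Wong [1] proved codimension one stability of the catenoid in $\mathbb R^{1+3}$, with decay rate $t^{-1/2}$. Their perturbations are invariant under all rotations about the axis and under reflection in the plane of the neck.

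For the $n$-dimensional catenoid in $\mathbb R^{1+(n+1)}$, codimension one stability modulo translations and boosts is known without symmetry. It is due to Lührmann, Oh and Shahshahani [3] for $n\ge5$, Oh and Shahshahani [4] for $n=3$, and Tang [5] for $n=4$.

For the classical catenoid, $n=2$, I know of no global result removing either symmetry in [1]. Here waves decay only like $t^{-1/2}$, the neck traps null geodesics, and translations give zero-energy resonances instead of eigenfunctions.

### 1.2 Results

On $\Sigma=\mathbb R_y\times S^1_\theta$ put $r=\langle y\rangle=\sqrt{1+y^2}$. The catenoid and its unit normal are
$$x=(r\cos\theta,r\sin\theta,\operatorname{arsinh}y),\qquad \nu=r^{-1}(\cos\theta,\sin\theta,-y).$$
The metric is $dy^2+r^2d\theta^2$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(dA)$, where $dA=r\,dy\,d\theta$.

As in [1], solutions are normal graphs $(t,X)$ with $X=x+\phi(t,y,\theta)\nu$. The equation is
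$$\phi_{tt}+\mathcal L\phi=F(\phi),\qquad \mathcal L=-\Delta-2r^{-4},\tag{1.1}$$
with $F$ given in Section 2. By [1, §2.2.2], $\mathcal L$ has a positive, even, radial, exponentially decaying eigenfunction $g$, with $\mathcal Lg=-\omega_0^2g$, $\omega_0>0$ and $\|g\|=1$. Also $\mathcal L\nu_j=0$, but no $\nu_j$ belongs to $L^2$.

Let $Z$ denote any of $\partial_t,\partial_y,\partial_\theta$, and put
$$|f|_n=\sum_{|\alpha|\le n}|Z^\alpha f|,\qquad D=(D_0,D_1,D_2)=(\partial_t,\partial_y,r^{-1}\partial_\theta).$$
Without attempting to optimise, fix
$$k=10^5,\quad N=3k/2,\quad k_0=N/2+2,\quad 0<\eta\le10^{-5},\quad \delta=\eta/10,\quad\gamma=1/20 .$$
Write $\phi[0]=(\phi,\phi_t)|_{t=0}$. The data space $\mathcal X$ has the norm (with spatial derivatives only)
$$\|\Phi\|_{\mathcal X}=\|r^2|\Phi_0|_{N+1}\|+\|r^2|\Phi_1|_N\|.$$
With the weights
$$v=\langle t\rangle+r,\qquad\sigma=\langle t-r\rangle,\qquad\mu=\langle t\rangle^\delta+\langle t\rangle^\eta/r,$$
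define, for $T\le\infty$,
$$\|\phi\|_T=\sup_{0\le t\le T}\Big\|\mu^{-1}\Big(\sigma|D\phi|_k+\frac vr|\phi|_k\Big)\Big\|+\int_0^T\big\|r^{-1}|\phi_t|_{k_0}\big\|_{L^\infty}dt .$$

Fix an even $\beta\in C_c^\infty(-1,1)$ with $\int\beta=1$, and set $(\beta_1,\beta_2)=\pi^{-1}\beta(y)(\cos\theta,\sin\theta)$. For $a\in\mathbb R^5$ and $\Phi\in\mathcal X$ let
$$\Psi_a=(a_0g+a_1\beta_1+a_2\beta_2,\ a_3\beta_1+a_4\beta_2),$$
$$\ell(\Phi)=\big((\Phi_0+\omega_0^{-1}\Phi_1,g),\,(\Phi_0,\nu_1),\,(\Phi_0,\nu_2),\,(\Phi_1,\nu_1),\,(\Phi_1,\nu_2)\big).$$
Then $\ell(\Psi_a)=a$.

**Theorem 1.** There are $\varepsilon,\varepsilon_0,C>0$ such that the following holds whenever $\|\Phi\|_{\mathcal X}\le\varepsilon_0$.

1. There is exactly one $a=a(\Phi)\in\mathbb R^5$ for which the solution of (1.1) with $\phi[0]=\Phi+\Psi_a$ exists for all $t\ge0$ and satisfies $\|\phi[0]\|_{\mathcal X}+\sup_T\|\phi\|_T\le\varepsilon$.
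2. This solution satisfies $\sup_T\|\phi\|_T\le C\|\Phi\|_{\mathcal X}$ and
$$|\phi|_{k-4}\le C\|\Phi\|_{\mathcal X}\,\langle t+r\rangle^{-1/2}\langle t-r\rangle^{-1/2+\eta}.$$
3. The map $\Phi\mapsto a(\Phi)$ is Lipschitz, and $|a(\Phi)|\le C\|\Phi\|_{\mathcal X}^2$ on $\ker\ell$.

Thus, near $0$, the data of these solutions form a Lipschitz graph over $\ker\ell$, of codimension exactly five.

**Corollary 2.** Let $\mathcal G$ be a group of Euclidean symmetries of the catenoid that fixes no nonzero horizontal vector. If $\Phi$ is $\mathcal G$-invariant, then $a_1=\dots=a_4=0$. Hence the catenoid is codimension one stable among $\mathcal G$-invariant perturbations.

For example, $\mathcal G$ may be generated by the half-turn about the axis, or by $X\mapsto-X$. Taking all rotations removes the reflection hypothesis of [1]. Taking the full symmetry group recovers the main theorem of [1], now with uniqueness and with decay $t^{-1+\eta}$ in $r\le t/2$.

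The four extra conditions are already necessary for power-law decay of the linearised flow (Remark 12). I make no claim about data off the manifold, which might converge in some weaker sense to a drifting catenoid.

### 1.3 Method and standard tools

We couple slowly growing energies with decay estimates that lose derivatives, as in [6, 7]. The linear theory uses Morawetz's conformal multiplier [8] together with local smoothing, in the spirit of [9]. It also uses Darboux transforms, which were applied to the three-dimensional catenoid in [4].

Two further points make the argument close.

* At top order we let each angular derivative cost a factor $t^\eta$. Interpolation then absorbs any fixed polynomial loss in angular momentum, including the loss from trapping.
* A primitive of the resonant angular mode solves the scalar wave equation. The remaining obstruction is controlled by the nonlinear laws for momentum and centre of mass. The second term of $\mu$ accounts for the resulting motion of the neck.

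We use the standard local theory of quasilinear wave equations [10, Ch. 6], localised by finite speed of propagation and commuted with $\partial_\theta$. Small data in $\mathcal X$ give a unique solution with $\|r^2|\phi|_{N+1}\|$ locally bounded. It continues as long as $|\phi|_{k-4}$ stays small. On compact time intervals it depends Lipschitz continuously on the data in the norm $\sup_t\|r^2|\cdot|_N\|$. In particular it exists on $[-1,0]$, with uniform bounds there.

All our weights vary by bounded factors on the cells $[t-1,t]\times[j,j+1]\times S^1$. Weighted Sobolev and interpolation inequalities therefore follow by summing over cells. We often use $\sigma\lesssim v\lesssim r+\sigma\lesssim r\sigma$.

## 2. Structure of the equation

Put $\kappa=r^{-2}$ and $U=(z,p)=(\kappa\phi,D\phi)$. Write $\bar p=(-p_0,p_1,p_2)$ and $Q=p\cdot\bar p$. Let $\operatorname{div}$ be the spacetime divergence for $dt\,dA$ in the frame $D$.

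Since $D_1\nu=-\kappa D_1x$ and $D_2\nu=\kappa D_2x$, the induced metric and its volume density are
$$\mathfrak g=\operatorname{diag}\big(-1,(1-z)^2,(1+z)^2\big)+p\otimes p,$$
$$\Lambda(U)=(1-z^2)\Big(1-p_0^2+\frac{p_1^2}{(1-z)^2}+\frac{p_2^2}{(1+z)^2}\Big)^{1/2}=1-z^2+\frac Q2+z(p_1^2-p_2^2)+O(|U|^4).\tag{2.1}$$
The Euler–Lagrange equation $\kappa\Lambda_z-\operatorname{div}\Lambda_p=0$ is (1.1), with
$$F=\operatorname{div}R_p-\kappa R_z,\qquad R=\Lambda-1+z^2-Q/2 .$$

On each half $\pm y\ge0$ let $\partial_+=\partial_t+\operatorname{sgn}(y)\partial_y$ and $\partial_-=\partial_t-\operatorname{sgn}(y)\partial_y$. The function $\psi=r^{1/2}\phi$ satisfies
$$\partial_-\partial_+\psi=r^{-2}\psi_{\theta\theta}-V_0\psi+r^{1/2}F,\qquad V_m:=(m^2-\tfrac14)r^{-2}-\tfrac54r^{-4}.\tag{2.2}$$

**Lemma 3.** On each half, $F$ is a finite sum of terms
$$c\,(Z^{\le1}D\phi)(Z^{\le2}\phi)\,\Xi,\qquad \Xi=r^{-2}\quad\text{or}\quad\Xi=r^{-1/2}Z^{\le1}\partial_+\psi .$$
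Here $Z^{\le j}$ is a derivative of order at most $j$, and $c$ is a smooth function of $y$ and the small quantities $Z^{\le2}\phi$, bounded with all derivatives.

*Proof.* $R$ is even in $p$ and $R(z,0)=0$, so $R(z,p)-R(0,p)=z\,O(|p|^2)$. This part gives terms with $\Xi=r^{-2}$. With $\Box=-\partial_t^2+\Delta$, the rest is
$$\big((1+Q)^{-1/2}-1\big)\Box\phi+\tfrac14(1+Q)^{-3/2}\big(\partial_+Q\,\partial_-\phi+\partial_-Q\,\partial_+\phi-2D_2Q\,D_2\phi\big),$$
where $Q=-\partial_+\phi\,\partial_-\phi+(D_2\phi)^2$.

Call $r^{-1/2}Z^{\le1}\partial_+\psi$ and $r^{-1}Z^{\le2}\phi$ good factors. We have $\partial_+\phi=r^{-1/2}\partial_+\psi-|y|\phi/(2r^2)$. Hence $Z^{\le1}\partial_+\phi$, $Z^{\le1}D_2\phi$ and $\Box\phi$ are combinations of good factors.

Every term above, except the one containing $(\partial_-\phi)^2\partial_+^2\phi$, is $Z^{\le1}D\phi$ times two good factors, and so has the required form. For the exceptional term, $\partial_+^2\phi$ is a combination of $r^{-1/2}Z^{\le1}\partial_+\psi$ and $r^{-2}\phi$. ∎

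**Conservation laws.** The ambient coordinates are $\mathfrak g$-harmonic, so $\Lambda\mathfrak g^{-1}Dt$ and $\Lambda\mathfrak g^{-1}DX^j$ are divergence free. We have
$$DX^j=\big(0,(1-z)D_1x^j,(1+z)D_2x^j\big)+\nu_jp.$$
Expansion in $U$ gives
$$\Lambda\mathfrak g^{-1}Dt=(-1,0,0)+E,\qquad \Lambda\mathfrak g^{-1}DX^j=Dx^j+\nu_j\bar p-\phi D\nu_j+J_j,$$
where $E$ and $J_j$ are smooth in $U$ and vanish to second order at $U=0$, uniformly on $\Sigma$. Using $\Delta x^j=0$, $\mathcal L\nu_j=0$ and the symmetry of $\mathfrak g$, we obtain
$$\operatorname{div}E=0,\qquad\operatorname{div}J_j=\nu_jF,\qquad J_j^0=E\cdot DX^j=\operatorname{div}(X^jE).\tag{2.3}$$

## 3. One-dimensional linear estimates

Consider, for $y\in\mathbb R$,
$$\chi_{tt}=\rho^{-1}(\rho\chi_y)_y-q\chi\tag{3.1}$$
in two cases.

* **Type I:** $q=0$, and $\rho$ is smooth, positive and even, with $\rho'=\operatorname{sgn}y+O(r^{-2})$ and $\rho''=O(r^{-3})$. Set $m=1$ in the constants below.
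* **Type II:** $\rho=r$ and $q=m^2r^{-2}-2r^{-4}$, with $m\ge2$.

In this section $\|\cdot\|$ is the norm of $L^2(\rho\,dy)$. With $\xi=\chi_t$, put
$$e=(\xi^2+\chi_y^2+q\chi^2)^{1/2},\qquad\mathcal N_t=\|\sigma e(t)\|+\|\chi(t)\|.$$
The function $\psi=\rho^{1/2}\chi$ solves $\psi_{tt}-\psi_{yy}+V\psi=0$. In type I, $V=-1/(4y^2)+O(|y|^{-3})$ at infinity. In type II, $V=V_m\approx q\approx m^2r^{-2}$. The energy $\|e\|^2=\int(\psi_t^2+\psi_y^2+V\psi^2)dy$ is conserved. By density, we may compute with smooth compactly supported data.

**Lemma 4.** Solutions of (3.1) satisfy $\int_{\mathbb R}\|r^{-3/2}\xi\|^2dt\lesssim m^2\|e\|^2$. In type II also $\int_{\mathbb R}\|r^{-3/2}\chi\|^2dt\lesssim\|e\|^2$.

*Proof. Type II.* With $\alpha=y/r$,
$$-\frac d{dt}\int\psi_t\big(\alpha\psi_y+\tfrac12\alpha'\psi\big)dy=\int\Big(\alpha'\psi_y^2-\big(\tfrac14\alpha'''+\tfrac12\alpha V'\big)\psi^2\Big)dy .$$
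Here $\alpha'=r^{-3}$. With $c=m^2-\frac14\ge\frac{15}4$, the coefficient of $\psi^2$ is
$$r^{-7}\big(\tfrac34+(c-\tfrac{11}2)y^2+cy^4\big)\gtrsim r^{-3}.$$
Thus $\iint r^{-3}(\psi_y^2+\psi^2)\lesssim\|e\|^2$. Multiplying the equation by $r^{-3}\psi$ then gives the bound for $\psi_t$.

*Type I.* The operator $-\partial_y^2+V$ is nonnegative with trivial kernel, and $V\in L^1$. It is therefore diagonalised by its scattering eigenfunctions [11, Ch. 5]. These solve $f''=(V-\omega^2)f$ for $\omega>0$, and $|f|^2+\omega^{-2}|f'|^2$ is bounded at $\pm\infty$ by an absolute constant.

We claim that $|f|\lesssim1$ uniformly in $y$ and $\omega$. The logarithmic derivative of $|f|^2+\omega^{-2}|f'|^2$ is at most $|V|/\omega$ in size. This proves the claim if $\omega\ge1$ or $|y|\ge1/\omega$.

For $1\le y\le1/\omega$, write $f=y^{1/2}w(\log y)$. Then $w''=c_*w$, where $c_*=y^2(V-\omega^2)+\frac14$ has bounded $L^1(d\log y)$ norm on this interval. The quantity $|w|/2+|w'|$ is $O(\omega^{1/2})$ at $y=1/\omega$, and its logarithmic derivative is at most $\frac12+2|c_*|$ in size. It is therefore $O(y^{-1/2})$, which means $|f|+y|f'|\lesssim1$. Negative $y$ are treated in the same way, and the ODE covers $|y|\le1$.

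Plancherel's theorem in $t$ now gives $\sup_y\int\psi_t^2\,dt\lesssim\|e\|^2$. ∎

We record two consequences. First, by duality, adding a source $f$ to (3.1) changes $\|e\|$ by at most
$$Cm\,\|r^{3/2}f\|_{L^2_tL^2}.\tag{3.2}$$
Second, let $I=[\tau,9\tau/8]$ with $\tau\ge1$. Then
$$\int_I\|r^{-3/2}\xi\|^2dt\lesssim m^2\tau^{-2}\mathcal N_\tau^2,\qquad\text{and in type II}\quad\int_I\|r^{-3/2}\chi\|^2dt\lesssim\tau^{-2}\sup_I\mathcal N_t^2 .\tag{3.3}$$
On $|y|\ge\tau/8$ this follows from the weight. On $|y|\le\tau/8$, use finite speed of propagation after cutting off the data at time $\tau$ between $|y|=\tau/4$ and $|y|=\tau/2$. The cut-off data have $\|e\|\lesssim\mathcal N_\tau/\tau$, and Lemma 4 applies.

**Lemma 5.** For every $\vartheta>0$, solutions of (3.1) satisfy $\mathcal N_t\lesssim_\vartheta m^2\langle t\rangle^\vartheta\mathcal N_0$.

*Proof. Type II.* Set
$$\mathcal K=\int\big((1+t^2+y^2)(\psi_t^2+\psi_y^2+V\psi^2)+4ty\psi_t\psi_y\big)dy .$$
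Then $\mathcal N_t^2\lesssim\mathcal K(t)$ and $\mathcal K(0)\lesssim\mathcal N_0^2$. Moreover
$$\mathcal K'=2t\int(2V+yV')\psi^2dy\lesssim m^2t\,\|r^{-2}\chi\|^2 .$$
The right side is $O(t\|e\|^2)$, so $\mathcal K\lesssim m^4\mathcal K(0)$ for $t\lesssim m^2$. By (3.3),
$$\sup_I\mathcal K\le\mathcal K(\tau)+Cm^2\tau^{-1}\sup_I\mathcal K .$$
Iterating from $\tau=2Cm^2$ shows that $\mathcal K\lesssim m^4\mathcal K(0)$ for all $t$.

*Type I.* For bounded times use $\frac d{dt}(\|re\|+\|\chi\|)\lesssim\|e\|$. Let $t\ge8$. Integrating $\chi_y$ from a point of $[t/4,t/2]$ and averaging over that point gives
$$\sup_{|y|\le t/2}|\chi|\lesssim t^{-1}(\log t)^{1/2}\mathcal N_t,\qquad\text{hence}\qquad\|v\chi/r\|\lesssim(\log t)\,\mathcal N_t .\tag{3.4}$$
These bounds do not use the equation.

With $\varsigma=\operatorname{sgn}y$, define
$$\mathfrak a=t\chi_t+\varsigma\rho\chi_y+\chi,\qquad\mathfrak b=\varsigma t\chi_y+\rho\chi_t .$$
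For $y\ne0$,
$$\mathfrak b_t=\varsigma\mathfrak a_y,\qquad\mathfrak a_t=\varsigma\rho^{-1}(\rho\mathfrak b)_y+2(1-\varsigma\rho')\chi_t .$$
Integration over the two half-lines yields
$$\frac d{dt}\big(\|\mathfrak a\|^2+\|\mathfrak b\|^2\big)=-4\rho^2\big(t\chi_t^2+\chi\chi_t+t\chi_y^2\big)\big|_{y=0}+4\int(1-\varsigma\rho')\chi_t\mathfrak a\,\rho\,dy,$$
$$\frac t2\frac d{dt}\|\chi\|^2=\int\chi\mathfrak a\,\rho\,dy+\int(\varsigma\rho'-1)\chi^2\rho\,dy+\rho^2\chi^2\big|_{y=0}.$$
The first boundary term is at most $\rho^2\chi^2|_{y=0}/t$.

Put $\mathcal K=\|\mathfrak a\|^2+\|\mathfrak b\|^2+\|e\|^2+\vartheta^2\|\chi\|^2$. Since $(t\pm\rho)(\chi_t\pm\varsigma\chi_y)=\mathfrak a\pm\mathfrak b-\chi$ and $\rho=r+O(1)$, we have $\mathcal N_t^2\lesssim_\vartheta\mathcal K$. By (3.4),
$$\mathcal K'\le\vartheta t^{-1}\mathcal K+C_\vartheta\big(t^{-2}\mathcal K+\|r^{-2}\xi\|\mathcal K^{1/2}\big).$$
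Now (3.3) gives $\sup_I\mathcal K\le\mathcal K(\tau)+(\vartheta/8+C_\vartheta\tau^{-1/2})\sup_I\mathcal K$. For small $\vartheta$, iteration gives $\mathcal K\lesssim_\vartheta t^{C\vartheta}\mathcal N_0^2$ with an absolute constant $C$. ∎

We now allow sources in both components:
$$\chi_t=\xi+G,\qquad\xi_t=\rho^{-1}(\rho\chi_y)_y-q\chi+f .\tag{3.5}$$
Define $e$ and $\mathcal N_t$ from $(\chi,\xi)$ as before, and put $s=|f|+|G_y|+(|G|+|G_t|)/r$.

**Proposition 6.** Suppose that $\mathcal N_0\le1$ and that, on $[0,T]$,
$$\|rs\|\le\langle t\rangle^{-1},\qquad\|r^{1/4}s\|\le\langle t\rangle^{-2+\gamma}.$$
Then, for $t\le T$ and $2\le\tau\le T$,
$$\mathcal N_t\lesssim m^3\langle t\rangle^{\delta/4},\qquad\|r^{-3/2}\xi\|_{L^2([\tau/2,\tau];L^2)}\lesssim m^4\tau^{-9/10}.$$

*Proof.* Lemma 5 handles the data and the sources in $t\le1$. Consider the solution with zero data generated by the sources restricted to a dyadic interval $[\tau,2\tau]$.

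Let $\zeta(y)$ be a smooth cutoff equal to $1$ for $r\le\tau^{1/5}$ and to $0$ for $r\ge2\tau^{1/5}$. On $[\tau,2\tau]$, the pair $(\chi,\xi+\zeta G)$ has sources
$$\big((1-\zeta)G,(1-\zeta)f\big)+\big(0,\zeta(f+G_t)\big).$$
The first has energy norm $\lesssim m\tau^{-1/20}\tau^{-2+\gamma}=m\tau^{-2}$. For the second,
$$\|r^{3/2}\zeta(f+G_t)\|\lesssim\tau^{9/20}\tau^{-2+\gamma}=\tau^{-3/2}.$$
Also $\|G\|\le\tau^{-1}$. The energy inequality and (3.2) give $\|e(t)\|\lesssim m/\tau$ for all $t\ge\tau$.

Since $\frac d{dt}(\|re\|+\|\chi\|)\lesssim\|e\|+m\|rs\|$, we get $\|re\|+\|\chi\|\lesssim m$, and so $\mathcal N_t\lesssim m$, on $[\tau,2\tau]$. For $t\ge2\tau$, apply Lemma 5 from time $2\tau$ and use $\sigma(t)\lesssim\sigma(t-2\tau)+\tau$. This gives $\mathcal N_t\lesssim m^3t^{\delta/8}$. Summing the $O(\log t)$ pieces proves the first estimate.

For the second, use Duhamel's formula on $I=[\tau,9\tau/8]$. By (3.3), Lemma 4 and Minkowski's inequality,
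$$\|r^{-3/2}\xi\|_{L^2(I;L^2)}\lesssim m\tau^{-1}\mathcal N_\tau+m^2\int_I\|s\|\,dt\lesssim m^4\tau^{-9/10}.\qquad∎$$

## 4. Bounds for the nonlinearity

Call a solution an *$\varepsilon$-solution on $[0,T]$* if $\|\phi[0]\|_{\mathcal X}+\|\phi\|_T\le\varepsilon$. In Sections 4 and 5, $\phi$ and $\tilde\phi$ are two $\varepsilon$-solutions with $\varepsilon$ small, and
$$u=\phi-\tilde\phi,\qquad d=\|u[0]\|_{\mathcal X}+\|u\|_T,\qquad\mathcal F=F(\phi)-F(\tilde\phi).$$
The choice $\tilde\phi=0$ is allowed. Implicit constants are independent of $T$ and $\varepsilon$.

**Lemma 7.** Let $\mathcal O$ be either $[0,T]\times\Sigma$ or its subset $\{r\ge t/4\}$. Let $0<\lambda\le1/100$ and $k\le n\le k+15$. Suppose that
$$\sup_t\big\|v^{-\lambda}\big(\sigma|Du|_n+\tfrac vr|u|_n\big)\big\|_{L^2(\mathcal O_t)}\lesssim d,\tag{4.1}$$
and that the same holds for $\phi$ and $\tilde\phi$ with $\varepsilon$ in place of $d$. Then in $\mathcal O$
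$$|u|_{n-1}\lesssim d\,v^{\lambda-1/2}\sigma^{-1/2},\qquad|\partial_+(r^{1/2}u)|_{n-4}\lesssim d\,v^{5\lambda}r^{-3/2},\tag{4.2}$$
and
$$\big\|r^2v^{1/2-7\lambda}\sigma^{3/2}|\mathcal F|_{n-5}\big\|_{L^2(\mathcal O_t)}\lesssim\varepsilon d .$$

*Proof.* Each bound for $u$ below also holds for $\phi$ and $\tilde\phi$, with $\varepsilon$ in place of $d$.

Sobolev's inequality gives $|Du|_{n-2}\lesssim d\,v^\lambda r^{-1/2}\sigma^{-1}$. For any $f$,
$$|\partial_y(v^{1-2\lambda}\sigma f^2)|\lesssim r\,v^{-2\lambda}\big(|vf/r|^2+|\sigma f_y|^2\big).$$
Integrating from infinity and using Sobolev's inequality on $S^1$ proves the first bound in (4.2).

Commute the difference of the equations (2.2) with $Z$, and integrate along $\partial_-$ back to $t=0$. The ray stays in $\mathcal O$. Along it $v$ is essentially constant, and $r$ increases as we go backwards. The initial term is $O(dv^{-2})$. Since at each point $r\gtrsim v$ or $\sigma\gtrsim v$, the integrals along the ray satisfy
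$$\int r^{-3/2}v^{-1/2}\sigma^{-1/2}\lesssim r^{-3/2},\qquad\int v^{-1}\sigma^{-2}\lesssim v^{-1},$$
with the right sides evaluated at the point under consideration. The linear terms of (2.2) therefore contribute $O(dv^\lambda r^{-3/2})$.

We apply Lemma 3 three times.

1. The trivial bound $|\Xi|_j\lesssim r^{-2}+|\phi|_{j+2}$ gives
$$r^{1/2}|\mathcal F|_{n-3}\lesssim\varepsilon d\,v^{3\lambda}\big(r^{-2}v^{-1/2}\sigma^{-3/2}+v^{-1}\sigma^{-2}\big).$$
Hence $|\partial_+(r^{1/2}u)|_{n-3}\lesssim d\,v^{3\lambda}r^{-1}$.
2. Inserting this bound gives $r^{1/2}|\mathcal F|_{n-4}\lesssim\varepsilon d\,v^{5\lambda}r^{-3/2}v^{-1/2}\sigma^{-3/2}$. This proves the second bound in (4.2).
3. Now $|\Xi|_{n-5}\lesssim v^{5\lambda}r^{-2}$, with an extra factor $d$ for differences. Put the first factor of Lemma 3 in $L^2$ by (4.1), and bound the second by (4.2). This proves the last claim. ∎

With $n=k$, the hypotheses hold everywhere for $\lambda=\eta$, and in $\{r\ge t/4\}$ for $\lambda=\delta$. In the latter region, integrate the second bound of (4.2) backwards along $\partial_+$ until $r=t/4$, $t=0$ or $y=0$. At that endpoint $v\approx\sigma$, and $\sigma$ is essentially constant on the ray. Thus $|r^{1/2}u|_{k-4}\lesssim d\sigma^{-1/2+5\delta}$. In $\{r\le t/4\}$ use the first bound of (4.2), where $\sigma\approx v$. Altogether,
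$$|u|_{k-4}\lesssim d\,v^{-1/2}\sigma^{-1/2+\eta}.\tag{4.3}$$
In particular,
$$|\phi|_{k-4}\lesssim\varepsilon\langle t\rangle^{-1/2},\qquad r^{-1}|\phi|_{k-4}\lesssim\varepsilon\langle t\rangle^{-1+\eta}.\tag{4.4}$$

**Lemma 8.** $\ \big\||u|_{N-1}+|Du|_{N-1}\big\|\lesssim d\,\langle t\rangle^{4+2\eta N}$.

*Proof.* Write $Sw=(\kappa w,Dw)$ and $S^*(z,p)=\kappa z-\operatorname{div}p$. The equation is $S^*\Lambda'(U)=0$.

Suppose $S^*(\mathbb ASw)=f$, where $\mathbb A=\Lambda''(0)+O(\varepsilon)$ is symmetric. The energy
$$\mathcal E[w]=\int\big(\tfrac12\mathbb ASw\cdot Sw-w_t(\mathbb ASw)^0\big)dA=\tfrac12\|Dw\|^2-\|\kappa w\|^2+O(\varepsilon\|Sw\|^2)$$
satisfies
$$\mathcal E'=\int\big(\tfrac12\mathbb A_tSw\cdot Sw+fw_t\big)dA .\tag{4.5}$$
Put $b(t)=\varepsilon\langle t\rangle^{-1}+\|r^{-1}(|\phi_t|_{k_0}+|\tilde\phi_t|_{k_0})\|_{L^\infty}$. Then $\int_0^tb\lesssim\varepsilon\log(2+t)$.

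*One solution.* Define
$$\mathcal W_n[\phi]=\|\phi/r\|+\sum_{i+c\le n}\langle t\rangle^{-\eta c}\|D^{i+1}\partial_\theta^c\phi\|,\qquad\mathcal W=\mathcal W_N[\phi].$$
We already know that $\mathcal W_0[\phi]\lesssim\varepsilon\langle t\rangle^\eta$. Let $\Gamma=\partial_t^j\partial_\theta^c$ with $1\le|\Gamma|\le N$. Removing one derivative from $\Gamma$ gives an operator $\Gamma'$ with
$$\|\Gamma\phi/r\|\le\|D\Gamma'\phi\|.\tag{4.6}$$

The function $w=\Gamma\phi$ solves $S^*(\Lambda''(U)Sw)=f$, where $f$ is a linear combination of terms
$$S^*\Lambda^{(l+1)}(U)[\Gamma_1U,\dots,\Gamma_lU],\qquad l\ge2,\quad|\Gamma_i|\ge1,\quad\Gamma_1\cdots\Gamma_l=\Gamma .$$
Put a factor with the largest $|\Gamma_i|$ in $L^2$. The others involve at most $k_0$ derivatives of $\phi$. By (4.4), the terms of degree at least three have norm $O(\varepsilon^2\langle t\rangle^{-1+\eta c}\mathcal W)$. By (2.1), the quadratic terms have the form
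$$O(1)\,(r^{-1}D^{\le2}\Gamma_1\phi)(r^{-1}D^{\le2}\Gamma_2\phi),\qquad|\Gamma_1|\le|\Gamma_2|.$$
If $\Gamma_1$ contains $\partial_t$, the first factor is $O(b)$. Otherwise it is $O(\varepsilon\langle t\rangle^{-1+\eta})$, and $\Gamma_2$ contains at most $c-1$ angular derivatives. In all cases $\|f\|\lesssim b\langle t\rangle^{\eta c}\mathcal W$.

Likewise (2.1) gives $|\mathbb A_tSw\cdot Sw|\lesssim b\,(|Dw|+|w|/r)^2$. Integrate (4.5) and induct on $|\Gamma|$, using (4.6). This gives
$$\sum_{|\Gamma|\le N}\langle t\rangle^{-2\eta c}\|D\Gamma\phi\|^2\lesssim\varepsilon^2\langle t\rangle^{2\eta}+\int_0^tb\,\mathcal W^2 .$$

Since $\Sigma$ has bounded geometry, spatial derivatives obey
$$\|\nabla^{i+2}w\|\lesssim\|\nabla w\|+\sum_{j\le i}\|\nabla^j\Delta w\|.$$
Apply this to $\Delta\Gamma\phi=\Gamma(\phi_{tt}-2\kappa^2\phi-F)$ and induct on the number of spatial derivatives. The terms from $F$ contribute $O(\varepsilon\mathcal W)$ and are absorbed. Hence $\mathcal W^2\lesssim\varepsilon^2\langle t\rangle^{2\eta}+\int_0^tb\mathcal W^2$. Gronwall's inequality gives $\mathcal W\lesssim\varepsilon\langle t\rangle$. The same holds for $\tilde\phi$.

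*The difference.* We have $S^*(\mathbb ASu)=0$ with $\mathbb A=\int_0^1\Lambda''(\tilde U+s(U-\tilde U))ds$. Commuting with $\Gamma$, $|\Gamma|\le N-1$, produces terms $S^*(\Gamma_1\mathbb A\,S\Gamma_2u)$ with $|\Gamma_1|\ge1$.

If $|\Gamma_1|\le N/2$, the preceding argument bounds them by $Cb\langle t\rangle^{\eta c}\mathcal W_{N-1}[u]$. Otherwise bound $u$ pointwise by (4.3) and the coefficient in $L^2$, which gives $O(\varepsilon d\langle t\rangle^{1+\eta N})$. The same splitting applies in the elliptic estimate.

Since $\mathcal W_0[u]\lesssim d\langle t\rangle^\eta$, Gronwall's inequality gives $\mathcal W_{N-1}[u]\lesssim d\langle t\rangle^{3+\eta N}$. Remove the time weights, and integrate in $t$ to bound $|u|_{N-1}$. ∎

**Corollary 9.** For $0\le t\le T$,
$$\big\|r^{1/2}v^{2-\gamma}|\mathcal F|_{k+10}\big\|\lesssim\big\|r^2v^{1/2-\gamma}\sigma^{3/2}|\mathcal F|_{k+10}\big\|\lesssim\varepsilon d,\tag{4.7}$$
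$$\big\|r^2v^{1/2-7\delta}\sigma^{3/2}\mathcal F\big\|_{L^2(r\ge t/4)}\lesssim\varepsilon d .\tag{4.8}$$

*Proof.* Estimate (4.8) is Lemma 7 with $n=k$ and $\lambda=\delta$.

For (4.7), interpolate $H^{k+16}$ between $H^k$ and $H^{N-1}$ on each cell $[t-1,t]\times[j,j+1]\times S^1$. The interpolation parameter is $\vartheta=16/(N-1-k)$. Take the trace at time $t$ and sum over $j$ by Hölder's inequality.

The weights in $\|\cdot\|_T$ are $O(v)$, so Lemma 8 gives (4.1) everywhere, with
$$n=k+15,\qquad\lambda=\eta+\vartheta(5+2\eta N)<1/140 .$$
The same applies to $\phi$ and $\tilde\phi$. Since $7\lambda<\gamma$, Lemma 7 proves (4.7). ∎

## 5. The main estimate

### 5.1 Momentum and centre of mass

Let $\zeta=\zeta_0(r/t)$, where $\zeta_0$ is smooth, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Thus $\zeta=0$ for $t\le2$. For $j=1,2$ define
$$M_j=(\phi,\nu_j),\qquad P_j=M_j'-\int\zeta J_j^0\,dA,\qquad Y_j=M_j-\int\zeta X^jE^0\,dA .$$
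Since $M_j''=(F,\nu_j)$, the identities (2.3) give
$$P_j'=\int(1-\zeta)\nu_jF\,dA-\int J_j\cdot D\zeta\,dA,\qquad Y_j'=P_j-\int X^jE\cdot D\zeta\,dA .$$

**Lemma 10.** The differences of these quantities for $\phi$ and $\tilde\phi$, denoted by the same letters, satisfy
$$|P_j'|\lesssim\varepsilon d\langle t\rangle^{-3+7\delta},\qquad|Y_j'-P_j|\lesssim\varepsilon d\langle t\rangle^{-2+2\delta},$$
$$|M_j-Y_j|\lesssim\varepsilon d\langle t\rangle^{-1+2\delta},\qquad|M_j'-P_j|\lesssim\varepsilon d\langle t\rangle^{-2+2\eta}.$$

*Proof.* By (4.8), $|\nu_j|\le1/r$ and Cauchy–Schwarz,
$$\int(1-\zeta)|\nu_j\mathcal F|\,dA\lesssim\varepsilon d\langle t\rangle^{-3+7\delta}.$$
The differences of $J_j$ and of $X^jE/r$ are $O((|U|+|\tilde U|)|Su|)$. By the definition of the norm,
$$\int_{r\le t/2}\mu^{-2}(|U|+|\tilde U|)|Su|\,dA\lesssim\varepsilon d\,t^{-2}.$$
On the support of $D\zeta$ we have $|D\zeta|\lesssim1/t$ and $\mu\lesssim t^\delta$. On the support of $\zeta$ we have $\mu\lesssim t^\eta$ and $r\mu^2\lesssim t^{1+2\delta}$. The four bounds follow. ∎

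**Lemma 11.** For an $\varepsilon$-solution on $[0,\infty)$, both $P_j$ and $Y_j$ tend to $0$ as $t\to\infty$.

*Proof.* Take $j=1$ and drop the index. By Lemma 10 with $\tilde\phi=0$, $P\to P_\infty$, and both $Y$ and $M$ equal $Y_\infty+tP_\infty+o(1)$ for some constant $Y_\infty$. So the Laplace transform satisfies
$$s^2\widehat M(s)=P_\infty+sY_\infty+o(s)\qquad(s\downarrow0).$$

Let $\varphi=\int\phi\cos\theta\,d\theta$ and $f=\int F\cos\theta\,d\theta$. Let $\mathcal L_1$ be the restriction of $\mathcal L$ to the first angular mode. Then
$$(\mathcal L_1+s^2)\widehat\varphi=\Upsilon:=s\varphi(0)+\varphi_t(0)+\widehat f,\qquad s^2\widehat M=\int\Upsilon\,dy .$$
By (4.7), $\int r^{3/2}|f|dy\lesssim\langle t\rangle^{-3/2+\gamma}$. Together with $\phi[0]\in\mathcal X$, this gives $\int r^{3/2}|\Upsilon|dy\lesssim1$.

Test against $w_s=sK_1(sr)$, where $K_1$ is the modified Bessel function. Its expansion at $0$ and its exponential decay give, for all $x>0$ and $0<c<1$,
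$$|1-xK_1(x)|\lesssim x^{3/2},\qquad|K_1''(x)-2x^{-2}K_1(x)|\lesssim_c x^{-1-c}.$$
On functions of $r$ we have $\Delta=(1-r^{-2})\partial_r^2+r^{-1}\partial_r$. Bessel's equation therefore gives
$$(\mathcal L_1+s^2)w_s=r^{-2}(\partial_r^2-2r^{-2})w_s=O(s^{2-c}r^{-3}).$$
Consequently
$$s^2\widehat M=\int\Upsilon(1-rw_s)\,dy+\int\widehat\varphi\,(\mathcal L_1+s^2)w_s\;r\,dy=O\big(s^{3/2}+s^{2-c}\sup_y|\widehat\varphi|\big).\tag{5.1}$$
By (4.4), $|\widehat\varphi|\lesssim s^{-1/2}$. Taking $c=1/4$ shows that $s^2\widehat M=o(s)$. Hence $P_\infty=Y_\infty=0$. ∎

**Remark 12.** For a solution of the linearised equation with data in $\mathcal X$, the left side of (5.1) is $M'(0)+sM(0)$. So a uniform bound $|\phi|\lesssim\langle t\rangle^\alpha$ forces $M_j'(0)=0$ if $\alpha<1$, and also $M_j(0)=0$ if $\alpha<0$.

### 5.2 Closing the estimates

Define
$$\mathcal B_T(\phi)=\big((\phi+\omega_0^{-1}\phi_t,g),Y_1,Y_2,P_1,P_2\big)\big|_{t=T}.$$
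Note that $\mathcal B_0(\phi)=\ell(\phi[0])$.

**Proposition 13.** Let $\varepsilon$ be small. Suppose that $T=\infty$, or that $\mathcal B_T(\phi)=\mathcal B_T(\tilde\phi)=0$. Then
$$\|u\|_T\lesssim\|u[0]\|_{\mathcal X},\qquad|\ell(u[0])|\lesssim\varepsilon\|u[0]\|_{\mathcal X}.$$

*Proof.* Put $\Theta=\|u[0]\|_{\mathcal X}+\varepsilon d$. By absorption, it suffices to prove $\|u\|_T\lesssim\Theta$ and $|\ell(u[0])|\lesssim\varepsilon d$. Write $u_m=\int ue^{-im\theta}d\theta$. Since $u$ is real, we need only consider $m\ge0$.

**Step 1: the five scalar quantities.** The function $h=(u,g)$ solves $h''-\omega_0^2h=(\mathcal F,g)$. Solve for $h'-\omega_0h$ forwards from $0$, and for $h'+\omega_0h$ backwards from $T$. The latter vanishes at $T$ if $T<\infty$, and is bounded if $T=\infty$. By (4.7),
$$|h'(0)+\omega_0h(0)|\lesssim\varepsilon d,\qquad|\partial_t^ih|\lesssim\Theta\langle t\rangle^{-2+\gamma}\quad(i\le k+1).\tag{5.2}$$

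Let $M=\int u_1dy=(u,\nu_1)-\mathrm i(u,\nu_2)$. Integrate Lemma 10 backwards from $T$, using Lemma 11 if $T=\infty$. For higher derivatives use $M''=\int\mathcal F_1dy$. This gives
$$|M|\lesssim\varepsilon d\langle t\rangle^{-1+7\delta},\qquad|\partial_t^iM|\lesssim\varepsilon d\langle t\rangle^{-2+\gamma}\quad(1\le i\le k+3).\tag{5.3}$$
At $t=0$ we obtain $|\ell(u[0])|\lesssim\varepsilon d$.

In Steps 2–4 we prove, for $\Gamma=\partial_t^j\partial_\theta^c$ with $|\Gamma|\le k$,
$$\big\|\mu^{-1}\big(\sigma|D\Gamma u|+\tfrac vr|\Gamma u|\big)\big\|\lesssim\Theta .\tag{5.4}$$
Let $u^\perp$ be $u$ with its modes $\pm1$ removed, and put $[f]_\tau=\|r^{-3/2}f\|_{L^2([\tau/2,\tau]\times\Sigma)}$. Define $Af=r^{-1}\partial_y(rf)$. We also prove
$$[\partial_tu^\perp]_\tau+[Au_1]_\tau\lesssim\Theta\tau^{-9/10}\qquad(2\le\tau\le T).\tag{5.5}$$

**Step 2: $m\ge2$.** The function $\partial_t^ju_m$ solves a type II system (3.5) with $G=0$ and $f=\partial_t^j\mathcal F_m$. By (4.7), the hypotheses of Proposition 6 hold up to a factor $C\Theta m^{j-k-10}$. Summing over $m$ and using $v/r\lesssim1+\sigma/r$ proves (5.4) and (5.5) for these modes.

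**Step 3: $m=0$.** Let $\tilde g=r^{1/2}g$, $w=\tilde g'/\tilde g$ and $B=\partial_y-w$. Then $-\partial_y^2+V_0=B^*B-\omega_0^2$ in $L^2(dy)$. This operator annihilates $\psi_*=yr^{-1/2}$.

The function $B\psi_*$ is even. It is positive, because the Wronskian identity gives
$$\tilde g\,B\psi_*=\omega_0^2\int_y^\infty\tilde g\psi_*>0\qquad(y\ge0).$$
Since $V_0$ is analytic and $O(y^{-2})$ at infinity, $\tilde g$ has a termwise differentiable expansion $e^{-\omega_0|y|}(c_0+c_1|y|^{-1}+\cdots)$ with $c_0>0$ [12, Ch. 7]. Hence $w'=O(r^{-3})$, and $\rho=(B\psi_*/\omega_0)^2$ is of type I.

Moreover $(BB^*-\omega_0^2)\rho^{1/2}=0$. Therefore, with $\psi=r^{1/2}\partial_t^ju_0$, the function $\chi=\rho^{-1/2}B\psi$ solves (3.5) with
$$G=0,\qquad f=\rho^{-1/2}B(r^{1/2}\partial_t^j\mathcal F_0).$$
Proposition 6 and (3.4) give
$$\|\sigma\chi_t\|+\|\sigma\chi_y\|+\|v\chi/r\|\lesssim\Theta\langle t\rangle^{\delta/2},\qquad[\chi_t]_\tau\lesssim\Theta\tau^{-9/10}.$$

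To return to $\psi$, write any function as $\varphi=\tilde g\int_0^y\tilde g^{-1}B\varphi+c\tilde g$. The integral kernel is $O(e^{-\omega_0|y-y'|})$, and $c$ is found by pairing with $\tilde g$. For $W\in\{\sigma,v/r,r^{-3/2}\}$, Young's inequality gives
$$\|W\varphi\|_{L^2(dy)}\lesssim\|WB\varphi\|_{L^2(dy)}+W|_{y=0}\Big|\int\varphi\tilde g\,dy\Big|.$$
Apply this to $\psi$ and $\psi_t$, using (5.2). Then apply it to $\psi_y$, using $B\psi_y=(B\psi)_y+w'\psi$ and $\int\psi_y\tilde g=-\int\psi\tilde g'$. This proves (5.4) and (5.5) for $m=0$.

**Step 4: $m=1$.** A computation gives $\mathcal L_1=-\partial_yA$, so
$$\partial_t^2u_1=\partial_yAu_1+\mathcal F_1 .\tag{5.6}$$
Define
$$\chi=\int_{-\infty}^y(u_1-M\beta),\qquad G=\int_{-\infty}^y(\mathcal F_1-M''\beta).$$
Both vanish at both ends, and
$$\chi_{tt}=r^{-1}(r\chi_y)_y+G+MA\beta .\tag{5.7}$$
This equation is of type I with $\rho=r$. Hardy's inequality reads $\|r^i\int_y^\infty f\|\lesssim\|r^{i+1}f\|$ on $y\ge0$, for $i=0,1$. It shows that the initial norms $\mathcal N_0$ used below are $O(\Theta)$.

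*(a) Derivatives of $u_1$.* For $j\le k$, the pair $(\partial_t^{j+1}\chi,\ A\partial_t^ju_1)$ solves (3.5) with sources $(\partial_t^jG,\ \partial_t^{j+1}M\,A\beta)$. By (4.7) and Cauchy–Schwarz,
$$|\partial_t^iG|\lesssim\varepsilon d\,r^{-1/2}v^{-2+\gamma}\qquad(i\le k+1).$$
Together with (4.7) and (5.3), this verifies the hypotheses of Proposition 6 up to a factor $C\Theta$. Since $u_1=\chi_y+M\beta$, we obtain (5.5) and
$$\|\sigma\partial_t^{j+1}u_1\|+\|\sigma A\partial_t^ju_1\|\lesssim\Theta\langle t\rangle^{\delta/4}.\tag{5.8}$$
As $v/r\lesssim\sigma$ and $A=\partial_y+O(1/r)$, the only quantity in (5.4) still to be bounded is $\|\mu^{-1}vu_1/r\|$.

*(b) The function $u_1$.* We have $\int\|G\|dt+\|M\|_{L^2_t}\lesssim\Theta$. The energy inequality for (5.7), with (3.2), gives $\|u_1\|\lesssim\Theta$. This suffices where $r\ge t/2$, and for bounded $t$.

Write $G$ as an integral from the nearer end. Use (4.7) on the part of the integral in $r\le t/4$, and (4.8) on the rest. This gives
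$$|G|\lesssim\varepsilon d\,\big(r^{-2}v^{-2+\gamma}+v^{-3+7\delta}\big),\qquad\text{so}\qquad\|r(G+MA\beta)\|\lesssim\Theta\langle t\rangle^{-1+7\delta}.$$
By Lemma 5, a free wave satisfies $\|\chi_y\|_{L^2(|y|\le1)}\lesssim\langle t\rangle^{-1+\delta}\mathcal N_0$. Duhamel's formula for (5.7) gives
$$\|u_1\|_{L^2(|y|\le1)}\lesssim\Theta\langle t\rangle^{-1+7\delta}+\Theta\int_0^t\langle t-s\rangle^{-1+\delta}\langle s\rangle^{-1+7\delta}ds\lesssim\Theta\langle t\rangle^{-1+8\delta}.$$
Now integrate $\partial_y(ru_1)=rAu_1$ and use (5.8). For $r\le t/2$,
$$|u_1|\lesssim\Theta\big(r^{-1}t^{-1+8\delta}+t^{-1+\delta/4}\big).$$
Since $\eta=10\delta$, this gives $\mu^{-1}v|u_1|/r\lesssim\Theta\,r^{-1}t^{-3\delta/4}$. The right side has norm $O(\Theta)$ in $L^2(r\le t/2)$. This completes the proof of (5.4) and (5.5).

**Step 5: the full norm.** Use
$$u_{yy}=u_{tt}-yr^{-2}u_y-r^{-2}u_{\theta\theta}-2r^{-4}u-\mathcal F$$
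and induct on the number of $y$-derivatives. Then (5.4) and (4.7) bound the first part of $\|u\|_T$ by $C\Theta$. In particular,
$$[\,|u|_k]_\tau\lesssim\Theta\tau^{-1/2+\eta}.\tag{5.9}$$

Interpolation between (5.5) and (5.9) gives
$$[\,|\partial_tu^\perp|_{4k/5}]_\tau+[\,|Au_1|_{4k/5}]_\tau\lesssim\Theta\tau^{-0.55}.$$
By (5.6), $|\partial_t^2u_1|_{4k/5-1}$ obeys the same bound. Apply the one-dimensional inequality
$$[f_t]_\tau\lesssim[f]_\tau^{1/2}[f_{tt}]_\tau^{1/2}+\tau^{-1}[f]_\tau$$
to the derivatives of $u_1$. With (5.9), it yields $[\,|u_t|_{4k/5-1}]_\tau\lesssim\Theta\tau^{-0.52}$.

Since $k_0+2\le4k/5-1$, Sobolev's inequality and Cauchy–Schwarz give
$$\int_{\tau/2}^\tau\|r^{-1}|u_t|_{k_0}\|_{L^\infty}dt\lesssim\Theta\tau^{-0.02}.$$
Sum dyadically. The interval $t\le2$ is covered by the first part of the norm. Hence $\|u\|_T\lesssim\Theta$. ∎

## 6. Proofs of the main results

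**Proof of Theorem 1.** Fix $\varepsilon$ so that Proposition 13 holds. Let $\phi^a$ be the solution with data $\Phi+\Psi_a$. Let $\mathcal U$ be the set of $(T,a)\in[0,\infty)\times\mathbb R^5$ such that $\phi^a$ exists on $[0,T]$ and
$$\|\phi^a[0]\|_{\mathcal X}+\|\phi^a\|_T<\varepsilon .$$
By the local theory, $\mathcal U$ is relatively open and $(T,a)\mapsto\mathcal B_T(\phi^a)$ is continuous on it.

At a zero of this map, Proposition 13 with $\tilde\phi=0$ gives $|\ell(\Phi)+a|\lesssim\varepsilon(\|\Phi\|_{\mathcal X}+|a|)$. Hence, for $\varepsilon$ and $\varepsilon_0/\varepsilon$ small,
$$|a|+\|\phi^a[0]\|_{\mathcal X}+\|\phi^a\|_T\le C\|\Phi\|_{\mathcal X}<\varepsilon/2 .\tag{6.1}$$

Suppose that zeros $(T_n,a_n)$ converge to $(T,a)$. By continuous dependence, $\phi^a$ obeys (6.1) on every compact part of its interval of existence before time $T$. By (4.3) it continues to $[0,T]$, and $(T,a)$ is a zero in $\mathcal U$. So for each $T_1$, the zeros with $T\le T_1$ form a compact subset of $\mathcal U$.

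By homotopy invariance, the Brouwer degree of $a\mapsto\mathcal B_T(\phi^a)$ on the slice $\mathcal U_T$ is independent of $T$. At $T=0$ the map is $a\mapsto\ell(\Phi)+a$, and its zero lies in $\mathcal U_0$. The degree is therefore $1$, and there is a zero $a_T$ for every $T$.

Take a limit point $a$ of $a_T$ as $T\to\infty$. The same continuation argument shows that $\phi^a$ is global and satisfies (6.1) for all $T$. This proves existence in part 1. Part 2 follows from (6.1) and (4.3).

Finally, let $\Phi+\Psi_a$ and $\tilde\Phi+\Psi_{\tilde a}$ generate global $\varepsilon$-solutions. Proposition 13 with $T=\infty$ gives
$$|a-\tilde a+\ell(\Phi-\tilde\Phi)|\lesssim\varepsilon\big(\|\Phi-\tilde\Phi\|_{\mathcal X}+|a-\tilde a|\big).$$
This proves uniqueness and the Lipschitz bound. When $\tilde\phi=0$, (6.1) allows us to replace $\varepsilon$ here by $C\|\Phi\|_{\mathcal X}$, which gives the quadratic bound on $\ker\ell$. ∎

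**Proof of Corollary 2.** A symmetry of the catenoid preserves $\nu$ and acts on $\Sigma$ by $(y,\theta)\mapsto(\pm y,\pm\theta+c)$. It preserves the equation, the norms and $g$. It transforms $(a_1,a_2)$ and $(a_3,a_4)$ as horizontal vectors. If $\Phi$ is $\mathcal G$-invariant, uniqueness in Theorem 1 makes both vectors $\mathcal G$-invariant. Hence both vanish. ∎
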